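\documentclass[11pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{bigtheorem}{Theorem}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\p}{\partial}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title{The Calder\'on problem for sub-Riemannian Laplacians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
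We study the Calder\'on problem for the sub-Laplacian of a compact sub-Riemannian manifold with boundary. This corresponds to an anisotropic conductivity that is only positive semidefinite and satisfies H\"ormander's condition. We prove that the Dirichlet-to-Neumann map on an open subset of the boundary determines, modulo diffeomorphisms, the Taylor series of the conductivity at its non-characteristic points. We then prove that it determines a real-analytic equiregular sub-Riemannian manifold of dimension at least $3$ up to isometry. The rank, step and topology are arbitrary, and the boundary may have characteristic points. Equiregularity can be dropped if the map is also known for one positive mass. Analyticity cannot be replaced by smoothness: we construct a continuum of non-isometric smooth sub-Riemannian metrics on a ball whose Dirichlet-to-Neumann maps agree outside an arbitrarily small cap.
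\end{abstract}

\tableofcontents

\section{Introduction}

Calder\'on \cite{Cal} asked whether the conductivity of a body can be found from measurements of voltage and current on its surface. For a positive definite anisotropic conductivity in dimension $n\geq3$, this amounts to asking whether a compact Riemannian manifold is determined up to isometry by the Dirichlet-to-Neumann map of its Laplacian. The question makes equally good sense for a medium that conducts only in certain directions, provided that these directions generate all others under Lie brackets. The geometry is then sub-Riemannian, and the Laplacian is replaced by a sub-Laplacian, which is hypoelliptic but not elliptic. Contact manifolds, strictly pseudoconvex CR manifolds and Carnot groups all carry such operators.

In this paper we settle the sub-Riemannian Calder\'on problem with local data in both the real-analytic and the smooth categories. The answer is positive in the first and negative in the second.

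\vspace{5pt}

Much is known for elliptic operators. Lee and Uhlmann \cite{LeeU} read off the Taylor series of a Riemannian metric at the boundary from the symbol of the Dirichlet-to-Neumann map. Lassas and Uhlmann \cite{LU} recovered real-analytic manifolds from local data, and Lassas, Taylor and Uhlmann \cite{LTU} gave a proof in which the Green's kernel embeds the manifold in a function space; see also \cite{LLS}. This scheme has since been applied to differential forms \cite{KLU,JW}, connections \cite{GK} and Beltrami fields \cite{EV}, and there are related results for metrics with a potential \cite{CLLT} and for quasianalytic metrics \cite{CJLT}. Our starting point is the work of Valero \cite{V} on the Dirac operator with chiral boundary conditions, continued in \cite{V2}. There the high-frequency expansion of the boundary map gives the Taylor series of the data, a mass term removes the conformal ambiguity, and the embedding argument is adapted to a Green's kernel that does not vanish on the boundary. For smooth Riemannian metrics in dimension $n\geq3$, uniqueness from an arbitrary open subset of the boundary has recently been announced in \cite{OAI}. We do not use that theorem.

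All of these results rely on ellipticity, and to our knowledge no uniqueness theorem for an unknown sub-Riemannian metric was available, even for real-analytic metrics on the Heisenberg distribution. Each stage of the elliptic argument meets an obstacle. The Dirichlet-to-Neumann map is not a classical pseudodifferential operator. Harmonic functions need not be analytic when the coefficients are \cite{BG}, so one cannot count on the analyticity of the Green's embedding. The exponential map gives no normal coordinates in which to continue an isometry. Finally, characteristic points of a smooth boundary can be irregular for the Dirichlet problem \cite{HH}, so the Green's kernel need not tend to zero there.

On the side of non-uniqueness, the cloaking examples of \cite{GLU} use conductivities that are degenerate and singular. Daud\'e, Kamran and Nicoleau \cite{DKN} turned the failure of unique continuation for H\"older coefficients \cite{Mil} into counterexamples with local data. Smooth elliptic counterexamples are known for problems with a fixed potential or a non-zero frequency \cite{DEHKN}. Our counterexample uses the mechanism of \cite{DKN}, but it is smooth up to the boundary and has no zeroth-order term.

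\subsection{Main Results}

Let $M$ be a compact connected $n$-manifold with non-empty smooth boundary, $n\geq 2$. A \emph{sub-Riemannian structure} is a symmetric bilinear form $g$ on $T^*M$ which can be written near each point as
\begin{equation}\label{sos}
g=\sum_{k=1}^r X_k\otimes X_k,
\end{equation}
where the vector fields $X_k$ and their iterated brackets span the tangent space at every point. Thus $g$ is a cometric, and its rank may vary. Given a positive density $\mu$, the \emph{sub-Laplacian} is $\Delta u=\dv_\mu(g\,du)$ and the \emph{conductivity} is $\gamma=g\otimes\mu$. For a non-empty open set $\Gamma\subseteq\p M$ and a mass $m\geq0$, the local Dirichlet-to-Neumann map of $-\Delta+m^2$ is given by the quadratic form
\begin{equation}\label{DN}
\langle\Lambda_{g,\mu,m,\Gamma}f,f\rangle=\inf\Big\{\int_M\big(g(du,du)+m^2u^2\big)\mu \;:\; u\in C^\infty(M),\ u|_{\p M}=f\Big\}
\end{equation}
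on real $f\in C_c^\infty(\Gamma)$. For $m=0$ it depends only on $\gamma$, so it is invariant under the conformal change $(g,\mu)\mapsto(\rho^{-1}g,\rho\mu)$. If $g$ is equiregular, as it is for contact manifolds and Carnot groups, there is a canonical density, Popp's volume $P_g$ (see Section \ref{sec:sR}). The choice $\mu=P_g$ gives the intrinsic sub-Laplacian, which generalizes the Laplace--Beltrami operator.

We compare two triples $(M_i,g_i,\mu_i)$, $i=1,2$, whose boundaries are identified along $\Gamma$, and we write $\gamma_i$ and $\Lambda_{i,m}$ for their conductivities and local maps. We regard $M_i$ as a compact domain in a connected manifold $N_i$ without boundary, to which $g_i$ and $\mu_i$ extend. The data are called \emph{real-analytic} if $N_i$, $\mu_i$, the fields in \eqref{sos}, and the two copies of $\Gamma$ together with their identification are real-analytic.

A boundary point is \emph{non-characteristic} if some $X_k$ is transverse to the boundary there. By the bracket condition, such points form a dense open subset of the boundary. Our first result concerns these points.

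\begin{bigtheorem}\label{thmA}
Suppose that $\Lambda_{1,0}=\Lambda_{2,0}$, and let $p\in\Gamma$ be non-characteristic for both structures. Then there is a diffeomorphism $j$ between neighbourhoods of $p$ in $M_1$ and $M_2$, equal to the identity on $\Gamma$, such that:
\begin{enumerate}
\item[(1)] $j^*\gamma_2-\gamma_1$ vanishes to infinite order along $\Gamma$;
\item[(2)] if also $\Lambda_{1,m}=\Lambda_{2,m}$ for one $m>0$, then so do $j^*g_2-g_1$ and $j^*\mu_2-\mu_1$.
\end{enumerate}
If the data are real-analytic, then so is $j$.
\end{bigtheorem}

Our main result is the following global uniqueness theorem.

\begin{bigtheorem}\label{thmB}
Suppose that the data are real-analytic and that $\Lambda_{1,0}=\Lambda_{2,0}$.
\begin{enumerate}
\item[(1)] If $n\geq3$ and $g_1,g_2$ are equiregular, there is a real-analytic diffeomorphism $\vp:M_1\to M_2$ with $\vp|_\Gamma=\id$ and $\vp^*\gamma_2=\gamma_1$. If $\mu_i=P_{g_i}$ for $i=1,2$, then $\vp$ is an isometry.
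\item[(2)] If $n\geq2$ and $g_1,g_2$ are arbitrary, and if $\Lambda_{1,m}=\Lambda_{2,m}$ for one $m>0$, there is a real-analytic diffeomorphism $\vp:M_1\to M_2$ with $\vp|_\Gamma=\id$, $\vp^*g_2=g_1$ and $\vp^*\mu_2=\mu_1$.
\end{enumerate}
\end{bigtheorem}

Part (2) covers structures of Grushin and Martinet type, even when $\Gamma$ lies in the singular set. As in \cite{V}, the mass serves to break the conformal symmetry. For scalar conductivities no ambiguity remains.

\begin{corollary}\label{cor}
Let $(M,g,\mu)$ and $\Gamma$ be real-analytic, with $g$ of constant rank. Then a positive real-analytic function $\sigma$ on $M$ is determined by the local Dirichlet-to-Neumann map of the equation $\dv_\mu(\sigma g\,du)=0$.
\end{corollary}

Our last result shows that the smooth Riemannian theorem of \cite{OAI} has no sub-Riemannian counterpart.

\begin{bigtheorem}\label{thmC}
Let $n\geq3$. There are a closed unit ball $M\subset\R^n$, an open set $\Gamma\subset\p M$ whose complement is a cap as small as we please, and a continuum of pairwise non-isometric smooth equiregular structures $g_\ve$ on $M$, such that $\Lambda_{g_\ve,P_{g_\ve},0,\Gamma}$ does not depend on $\ve$. For $n=3$, they are all metrics on the standard contact distribution.
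\end{bigtheorem}

We do not treat smooth structures with data on the entire boundary, nor the global problem for non-equiregular structures when only $m=0$ is available.

\vspace{5pt}

Section \ref{sec:prelim} collects background material. In Section \ref{sec:bd} we prove Theorem \ref{thmA} and Corollary \ref{cor}. In place of the symbol calculus we use oscillating boundary data, in the tradition of \cite{KV,KY}, in coordinates adapted to a harmonic function. In Section \ref{sec:rec} we prove Theorem \ref{thmB}. The main new step is Proposition \ref{prop:ext}, which continues local isometries by means of the Hamiltonian flow. The Green's embedding is then needed only to rule out monodromy and escape through the boundary, and no regularity of it is required. Theorem \ref{thmC} is proved in Section \ref{sec:non}.

\section{Preliminaries}\label{sec:prelim}

We recall the facts about sub-Laplacians that we need, set up the Dirichlet problem, and prove a lemma on broken geodesics. General references are \cite{ABB,Mon}. Throughout, $M\subset N$, $g$ and $\mu$ are as above, and $M^\circ$ is the interior of $M$.

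\subsection{Sub-Riemannian structures and sub-Laplacians}\label{sec:sR}

Let $D_x=g(T_x^*N)$, which is the span of the vectors $X_k(x)$. Vector fields tangent to a submanifold have brackets tangent to it. Therefore:
\begin{equation}\label{nonint}
\text{no non-empty submanifold $S$ with $\dim S<n$ has $D_x\subseteq T_xS$ for all $x\in S$.}
\end{equation}
Locally $\Delta=\sum_k\big(X_k^2+(\dv_\mu X_k)X_k\big)$, so the following classical results apply. Parts (i) and (ii) are due to H\"ormander \cite{Hor}, and parts (iii) and (iv) to Bony \cite[\S\S3--4]{Bony}.

\begin{theorem}\label{classical}
Let $\Omega\subseteq N$ be open and connected.
\begin{enumerate}
\item[(i)] For each compact $K\subset N$ there are $\delta,C>0$ such that $\|u\|_{H^\delta}^2\leq C\int(g(du,du)+u^2)\mu$ for all smooth real $u$ supported in $K$.
\item[(ii)] If $u$ is a distribution on $\Omega$ and $\Delta u$ is smooth, then $u$ is smooth.
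\item[(iii)] If $u\in C^\infty(\Omega)$, $u\geq0$ and $\Delta u\leq0$, then $u>0$ everywhere or $u\equiv0$.
\item[(iv)] Suppose that $\mu$ and the $X_k$ are real-analytic. If $\Delta u=0$ in $\Omega$ and $u$ vanishes on a non-empty open subset, then $u\equiv0$.
\end{enumerate}
\end{theorem}

Let $D^k_x$ be the span at $x$ of the brackets of length at most $k$, with $D^0=0$. The structure is \emph{equiregular} if every $\dim D^k_x$ is independent of $x$. In that case, iterated brackets define surjective bundle maps $D^{\otimes k}\to D^k/D^{k-1}$, and the inner product that $g$ induces on $D$ gives quotient inner products on the bundles $D^k/D^{k-1}$. The product of their volume elements is a density on the manifold. This is \emph{Popp's volume} $P_g$ \cite[Ch.~10]{Mon}, \cite{BR}. It is natural under diffeomorphisms and real-analytic when the structure is. From the construction,
\begin{equation}\label{popp}
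P_{\rho^{-1}g}=\rho^{Q/2}P_g,\qquad Q=\sum_k k\dim(D^k/D^{k-1})\geq n,
\end{equation}
for every positive function $\rho$.

\begin{lemma}\label{lem:popp}
Let $g$ be equiregular and $n\geq3$. There is a unique positive multiple $\hat g$ of $g$ with $\hat g\otimes P_{\hat g}=g\otimes\mu$. It is real-analytic if $g$ and $\mu$ are.
\end{lemma}

\begin{proof}
By \eqref{popp}, the condition on $\hat g=\rho^{-1}g$ reads $\rho^{Q/2-1}=\mu/P_g$, and $Q>2$.
\end{proof}

In particular, a diffeomorphism that preserves $\gamma$ also preserves $\hat g$ and $P_{\hat g}$.

\subsection{The Dirichlet problem and the Dirichlet-to-Neumann map}

Consider the bilinear form
\[
E_m(u,v)=\int_M\big(g(du,dv)+m^2uv\big)\mu .
\]
Let $W(M)\subset L^2(M)$ be the completion of $C^\infty(M)$ in the norm $E_1(u,\bar u)^{1/2}$, and let $W_0(M)$ be the closure of $C_c^\infty(M^\circ)$. The latter contains all Lipschitz functions that vanish on $\p M$. If $u\in W_0(M)$ is extended by zero to $N$, then the distributions $X_ku$ are locally in $L^2$. Moreover,
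\begin{equation}\label{poinc}
\|u\|^2_{L^2}\leq C\,E_0(u,\bar u),\qquad u\in W_0(M).
\end{equation}
Indeed, $W_0(M)$ embeds compactly in $L^2$ by Theorem \ref{classical}(i). If \eqref{poinc} failed, there would thus be a non-zero $u\in W_0(M)$ whose extension by zero is annihilated by all the $X_k$. It would be annihilated by their brackets too, hence constant on $N$, hence zero.

Let $f\in C^\infty(\p M)$ have a smooth extension $U$. By \eqref{poinc} there is a unique $u_f\in U+W_0(M)$ that is $E_m$-orthogonal to $W_0(M)$, and it does not depend on $U$. The symmetric bilinear form associated with \eqref{DN} is
\begin{equation}\label{DNbil}
\langle\Lambda_{g,\mu,m,\Gamma}f,f'\rangle=E_m(u_f,U'),
\end{equation}
where $U'$ is any smooth extension of $f'$. The remainder $r=u_f-U$ satisfies $E_m(r,v)=\int_Mv\,(\Delta-m^2)U\,\mu$ for $v\in W_0(M)$. Taking $v=\bar r$ gives
\begin{equation}\label{rem}
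E_m(r,\bar r)^{1/2}\leq C\|(\Delta-m^2)U\|_{L^2}.
\end{equation}

\subsection{Normal geodesics}

Let $H(\xi)=\frac12g(\xi,\xi)$ on $T^*N$, and let $\vec H$ be its Hamiltonian vector field. A \emph{geodesic} will mean the projection of an integral curve $\xi(s)$ of $\vec H$. Its velocity is $g\xi$ and its speed is the constant $\sqrt{2H}$. In coordinates,
\[
\dot\xi_i=-\sum_k\langle\xi,X_k\rangle\,\langle\xi,\p_iX_k\rangle,\qquad |\langle\xi,X_k\rangle|\leq\sqrt{2H}.
\]
By Gronwall's inequality, an integral curve therefore exists for as long as its projection stays in a compact set. A \emph{broken geodesic} is a finite concatenation of geodesics. The next lemma follows the usual proof of the Chow--Rashevskii theorem.

\begin{lemma}\label{lem:chow}
For $p\in N$ and $\delta>0$, there are a neighbourhood $V$ of $p$ and a continuous map $V\times[0,1]\to N$, $(y,s)\mapsto c_y(s)$, such that each $c_y$ is a broken geodesic from $p$ to $y$ of length less than $\delta$.
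\end{lemma}

\begin{proof}
Call a local vector field \emph{geodesic} if its integral curves are geodesics of unit speed. Let $\xi\in T_x^*N$ satisfy $2H(\xi)=1$. Choose a hypersurface through $x$ transverse to $g\xi$, and extend $\xi$ along it to a section of $\{2H=1\}$. The geodesics issuing from this section foliate a neighbourhood of $x$, and their velocities form a geodesic field equal to $g\xi$ at $x$. Hence the values of geodesic fields span $D_x$ for every $x$.

We choose geodesic fields $Y_1,\dots,Y_n$ inductively so that
\[
\Psi_k(s_1,\dots,s_k)=e^{s_kY_k}\circ\cdots\circ e^{s_1Y_1}(p)
\]
is an embedding of a non-empty open subset of $\{|s_i|<\delta/2n\}$. We start from the point $\Psi_0=p$. If $k<n$, then by \eqref{nonint} there are a point $\Psi_k(s)$ and a geodesic field $Y_{k+1}$ that is not tangent there to the image of $\Psi_k$. Then $\Psi_{k+1}$ is an embedding near $(s,0)$.

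Fix $s^0$ in the domain of $\Psi_n$. The local diffeomorphism $R=e^{-s^0_1Y_1}\circ\cdots\circ e^{-s_n^0Y_n}$ takes $\Psi_n(s^0)$ to $p$. So $R\circ\Psi_n$ maps a neighbourhood of $s^0$ diffeomorphically onto a neighbourhood $V$ of $p$. Following the $2n$ flows in turn gives the paths $c_y$.
\end{proof}

\section{Boundary determination for $\Lambda_{g,\mu,m,\Gamma}$}\label{sec:bd}

We first remove the freedom of changing coordinates. We then construct approximate solutions that concentrate at the boundary, and use them to prove Theorem \ref{thmA}. Greek indices run from $1$ to $n-1$.

\subsection{A normal form for the conductivity}

\begin{lemma}\label{lem:nf}
Let $p\in\p M$ be non-characteristic, and let $x=(x^\alpha)$ be coordinates on $\p M$ near $p$. They extend to coordinates $(x,t)$ near $p$ in $N$, in which $M=\{t\geq0\}$ and
\begin{equation}\label{nf}
\gamma=\Big(\big(1+O(t^\infty)\big)\,\p_t\otimes\p_t+a^{\alpha\beta}(x,t)\,\p_\alpha\otimes\p_\beta\Big)\otimes dx\,dt .
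\end{equation}
For real-analytic data, the coordinates can be taken real-analytic.
\end{lemma}

\begin{proof}
Start from any coordinates $(x,s)$ with $M=\{s\geq0\}$. Then $\gamma^{ss}>0$ near $p$, so the Cauchy problem
\[
\Delta t=0,\qquad t|_{s=0}=0,\qquad \p_st|_{s=0}=1/\gamma^{ss}
\]
is non-characteristic. In the analytic case we solve it by the Cauchy--Kovalevskaya theorem. In the smooth case we solve it in formal power series and apply Borel's lemma, which gives $\Delta t=O(s^\infty)$.

The field $g\,dt$ is transverse to the boundary, and we extend the functions $x^\alpha$ from the boundary so as to be constant along it. In the resulting coordinates $(x,t)$ we have $\gamma^{t\alpha}=0$, and hence $(\Delta t)\mu=\p_t\gamma^{tt}\,dx\,dt$. On the boundary, the Jacobian of the change of coordinates is $\p_st$, so there $\gamma^{tt}=\gamma^{ss}(\p_st)^2/\p_st=1$. This proves \eqref{nf}.
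\end{proof}

Write $\mu=\nu\,dx\,dt$. Then
\begin{equation}\label{op}
\nu(\Delta-m^2)=\p_t\big(1+O(t^\infty)\big)\p_t+\p_\alpha a^{\alpha\beta}\p_\beta-m^2\nu,\qquad a^{\alpha\beta}=\nu\sum_kX_k^\alpha X_k^\beta .
\end{equation}
The matrix $a$ may vanish at $t=0$. It cannot vanish to infinite order along an open subset of the boundary, since all brackets of the $X_k$ would then be multiples of $\p_t$ there.

The order of vanishing in $t$ of a smooth function is upper semicontinuous in $x$. If it is finite somewhere in an open set, it therefore equals its minimum on a non-empty open subset. For $a$ this order is even, by \eqref{op}. So every non-empty open subset of the boundary chart contains another one, $\mathcal O$, over which
\begin{equation}\label{order}
a=t^{2\ell}\,\tilde a,\qquad \tilde a\ \text{smooth},\qquad \tilde a(x,0)\neq0,
\end{equation}
for some integer $\ell\geq0$.

\subsection{Oscillating solutions}

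Let $\cS_+$ be the Schwartz space of $[0,\infty)$. We use the standard fact that
\begin{equation}\label{ode}
\cS_+\to\cS_+\times\C,\qquad w\mapsto\big(w''-s^{2\ell}w,\ w(0)\big),
\end{equation}
is a topological isomorphism. (Solve by the Lax--Milgram lemma, obtain decay from weighted energy estimates, and differentiate the equation.) Let $\kappa_\ell$ be the preimage of $(0,1)$. The function $\kappa_\ell^2$ is convex and tends to zero, so a zero of $\kappa_\ell$ would force $\kappa_\ell$ to vanish on a half-line, and thus everywhere. Hence $\kappa_\ell>0$.

Assume \eqref{order}. Let $\chi\in C_c^\infty(\mathcal O)$ be real, and let $\xi\in\R^{n-1}$ be such that
\[
q(x):=\tilde a^{\alpha\beta}(x,0)\xi_\alpha\xi_\beta>0\quad\text{on }\supp\chi .
\]
Let $\cS$ be the space of smooth functions $w(x,s)$ on $\{s\geq0\}$ that vanish for $x\notin\supp\chi$ and decrease rapidly in $s$ together with all their derivatives. Fix a cut-off $\theta(t)$ with small support, equal to $1$ near $0$.

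\begin{proposition}\label{prop:wkb}
For each $K>0$ there are $w_0,\dots,w_J\in\cS$, with
\[
w_0(x,s)=\chi(x)\,\kappa_\ell\big(q(x)^{1/(2\ell+2)}s\big),
\]
such that, for $h=\lambda^{-1/(\ell+1)}$, the function
\begin{equation}\label{U}
U=e^{i\lambda x\cdot\xi}A,\qquad A(x,t)=\theta(t)\sum_{k=0}^Jh^kw_k(x,t/h),
\end{equation}
has boundary value $\chi e^{i\lambda x\cdot\xi}$ and satisfies $\|(\Delta-m^2)U\|_{L^\infty}=O(\lambda^{-K})$ as $\lambda\to\infty$.
\end{proposition}

\begin{proof}
On functions of the form \eqref{U}, the derivatives of $\theta$ and the term $O(t^\infty)$ in \eqref{op} contribute $O(\lambda^{-\infty})$, so we may ignore them. Put $t=hs$, conjugate \eqref{op} by $e^{i\lambda x\cdot\xi}$, and multiply by $h^2$. Since $\lambda h^{\ell+1}=1$, the result is
\[
\p_s^2+s^{2\ell}\big(i\xi_\alpha+h^{\ell+1}\p_\alpha\big)\tilde a^{\alpha\beta}(x,hs)\big(i\xi_\beta+h^{\ell+1}\p_\beta\big)-h^2m^2\nu(x,hs).
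\]
By Taylor's formula this equals $\sum_{k\leq J}h^kL_k+h^{J+1}R_h$, where $L_0=\p_s^2-q(x)s^{2\ell}$. The coefficients of the $L_k$ are polynomials in $s$, and those of $R_h$ are bounded by a polynomial in $s$, uniformly in $h$.

The substitution $s\mapsto q^{1/(2\ell+2)}s$ preserves $\cS$ and turns $L_0$ into a multiple of the operator in \eqref{ode}. So $L_0w_0=0$, and we can solve successively
\[
L_0w_k=-\sum_{l=1}^kL_lw_{k-l},\qquad w_k(x,0)=0,\qquad w_k\in\cS .
\]
Then $(\Delta-m^2)U=O(h^{J-1})$, and it remains to take $J$ large.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}

Apply Lemma \ref{lem:nf} to both manifolds, with the same coordinates $x$ on $\Gamma$. Let $j$ be the map that identifies the two charts. We must show that $a_1-a_2$ vanishes to infinite order at $t=0$, and in case (2) that $\nu_1-\nu_2$ does too.

Suppose that the first claim fails. By the discussion preceding \eqref{order}, there is an open set $\mathcal O$ over which $a_1$ and $a_2$ satisfy \eqref{order}, with exponents $\ell_1$ and $\ell_2$, and over which
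\[
a_1-a_2=t^db(x)+O(t^{d+1}),\qquad b(x)\neq0,
\]
for some $d\geq0$. Fix $x_0\in\mathcal O$. Choose $\xi$ outside the zero sets of the three non-zero quadratic forms $\tilde a_1(x_0,0)$, $\tilde a_2(x_0,0)$ and $b(x_0)$. Choose $\chi\not\equiv0$ with support so close to $x_0$ that $q_1,q_2>0$ and $b(x)(\xi,\xi)$ has a strict fixed sign on it.

Let $U_i=e^{i\lambda x\cdot\xi}A_i$ be given by Proposition \ref{prop:wkb} for the $i$-th structure, with $K=d+3$ and $h_i=\lambda^{-1/(\ell_i+1)}$. We regard each $U_i$ as a function on both manifolds. They have the same boundary value $f$, and $\|U_i\|_{C^1}=O(\lambda)$. Write $E^i_m$ for the energy form of $M_i$. By \eqref{DNbil}, \eqref{rem} and the symmetry of $\Lambda_{i,m}$,
\[
\langle\Lambda_{i,m}f,\bar f\rangle=E^i_m(U_1,\bar U_2)+O(\lambda^{1-K}),\qquad i=1,2 .
\]
Thus $\Lambda_{1,m}=\Lambda_{2,m}$ implies
\begin{equation}\label{small}
(E^1_m-E^2_m)(U_1,\bar U_2)=O(\lambda^{-d-2}).
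\end{equation}

Let $h=\min(h_1,h_2)$, so that $h\geq\lambda^{-1}$. The functions $A_i(x,hs)$ and their $x$-derivatives are uniformly bounded. For an index with $h_i=h$, they also decrease rapidly in $s$, uniformly in $\lambda$. As $\lambda\to\infty$ we have $A_i(x,hs)\to\chi(x)B_i(x,s)$, where
\[
B_i=\kappa_{\ell_i}\big(q_i^{1/(2\ell_i+2)}s\big)\ \text{ if }h_i=h,\qquad B_i=1\ \text{ otherwise.}
\]
In both cases $B_i>0$. For $m=0$, dominated convergence now gives
\[
(E^1_0-E^2_0)(U_1,\bar U_2)=\lambda^2h^{d+1}\Big(\iint s^d\,b(x)(\xi,\xi)\,\chi^2B_1B_2\,ds\,dx+o(1)\Big).
\]
The integral is not zero. This contradicts \eqref{small} and proves (1).

For (2), suppose that $\nu_1-\nu_2=t^db(x)+O(t^{d+1})$ over an open set, where $b$ is now a function without zeros. Shrink the set so that \eqref{order} holds, and repeat the construction with the given $m>0$. By (1), the gradient terms contribute $O(\lambda^{-\infty})$ to the left side of \eqref{small}, which therefore equals
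\[
m^2h^{d+1}\Big(\iint s^d\,b(x)\,\chi^2B_1B_2\,ds\,dx+o(1)\Big).
\]
This is again a contradiction. So $j^*\mu_2-\mu_1$ vanishes to infinite order, and by (1) so does $j^*g_2-g_1$. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
Apply Theorem \ref{thmA} to $(g,\sigma_1\mu)$ and $(g,\sigma_2\mu)$. We obtain an analytic local diffeomorphism $j$ of $M$ that fixes $\Gamma$ near $p$ and satisfies $j^*(\sigma_2\gamma)=\sigma_1\gamma$. In particular, $j^*g$ is a multiple of $g$. It suffices to prove that $j=\id$.

Use the coordinates of Lemma \ref{lem:nf} for $\gamma$. The rank of $g$ is at least $2$, so $a(p)\neq0$. For $\xi$ with $a(p)(\xi,\xi)>0$, let $\psi_\xi$ be the analytic solution near $p$ of
\[
\p_t\psi=i\sqrt{a^{\alpha\beta}\p_\alpha\psi\,\p_\beta\psi},\qquad\psi|_{t=0}=x\cdot\xi .
\]
This is the only analytic solution of $g(d\psi,d\psi)=0$ that has these boundary values and satisfies $\operatorname{Im}\p_t\psi(p)>0$. The function $\psi_\xi\circ j$ has the same three properties, so it equals $\psi_\xi$. The real and imaginary parts of the functions $\psi_\xi$ include a system of coordinates at $p$. Hence $j=\id$ near $p$, and $\sigma_1=\sigma_2$ by analyticity.
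\end{proof}

\section{Recovering analytic data from $\Lambda_{g,\mu,m,\Gamma}$}\label{sec:rec}

All data in this section are real-analytic. A \emph{local isomorphism} is a real-analytic local diffeomorphism, defined on an open set and not necessarily injective, that preserves both the sub-Riemannian structures and the densities. We first show that germs of local isomorphisms extend to neighbourhoods of a fixed size. We then introduce the Green's embedding and prove Theorem \ref{thmB}.

\subsection{Continuation of local isomorphisms}

It is classical that smooth isometries intertwine the geodesic flows; see \cite{Str}. By working on the cotangent bundle, one can use this to continue them along any geodesic, whether or not the exponential map is regular along it.

\begin{lemma}\label{lem:geo}
Let $\xi_1:[0,1]\to T^*N_1$ be an integral curve of $\vec H_1$, with projection $c_1$. Let $\vp$ be a germ at $c_1(0)$ of a local isomorphism into $N_2$, with cotangent lift $\Phi$. Suppose that the integral curve of $\vec H_2$ starting at $\Phi(\xi_1(0))$ exists on $[0,1]$, and let $c_2$ be its projection. Then $\vp$ continues analytically along $c_1$ through germs of local isomorphisms, which carry $c_1$ to $c_2$.
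\end{lemma}

\begin{proof}
Define a germ of an analytic diffeomorphism at $\xi_1(s)$ by
\[
\Phi_s=e^{s\vec H_2}\circ\Phi\circ e^{-s\vec H_1}.
\]
The map $\Phi$ is symplectic and $H_2\circ\Phi=H_1$. Hence $e^{s'\vec H_2}\circ\Phi\circ e^{-s'\vec H_1}=\Phi$ near $\xi_1(0)$ for small $s'$. It follows that $\Phi_{s+s'}$ and $\Phi_s$ are germs of a single map. So $(\Phi_s)$ is an analytic continuation of $\Phi$ along $\xi_1$.

Let $\pi_i:T^*N_i\to N_i$ be the projections and $\vartheta_i$ the tautological $1$-forms. The analytic identities
\[
d(\pi_2\circ\Phi_s)|_{\ker d\pi_1}=0,\qquad\Phi_s^*\vartheta_2=\vartheta_1,\qquad H_2\circ\Phi_s=H_1
\]
hold for $s=0$, and hence for all $s$. The first shows that $\pi_2\circ\Phi_s=\vp_s\circ\pi_1$ for an analytic germ $\vp_s$ at $c_1(s)$. This germ is a submersion, so it is a local diffeomorphism. The second identity says that $\Phi_s$ is the cotangent lift of $\vp_s$. By the third, the quadratic forms $\vp_s^*g_2$ and $g_1$ agree on an open subset of each nearby fibre, so they are equal. Finally, $(\vp_s)$ is an analytic continuation of $\vp$, so the identity $\vp_s^*\mu_2=\mu_1$ persists as well.
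\end{proof}

\begin{proposition}\label{prop:ext}
Let $p\in N_1$ and let $K\subset N_2$ be compact. Every sufficiently small neighbourhood $V$ of $p$ has the following property: each germ $\vp$ of a local isomorphism at a point $x\in V$, with $\vp(x)\in K$, extends to a local isomorphism $V\to N_2$.
\end{proposition}

\begin{proof}
Choose $\delta>0$ so small that all broken geodesics of length less than $2\delta$ starting in $K$ stay in a fixed compact subset of $N_2$. Take $V$ and $c_y$ from Lemma \ref{lem:chow}.

The two geodesics in Lemma \ref{lem:geo} have the same speed. Applying that lemma piece by piece, we can therefore continue $\vp$ along any broken geodesic from $x$ of length less than $2\delta$. The required integral curves of $\vec H_2$ exist because their projections stay in a compact set.

Continue $\vp$ backwards along $c_x$ to a germ $\psi$ at $p$, and then continue $\psi$ along $c_y$ to a germ $\psi_y$ at $y$. A finite chain of analytic maps that continues $\psi$ along $c_y$ also continues it along $c_{y'}$ when $y'$ is close to $y$. So the $\psi_y$ are the germs of one local isomorphism on $V$, and $\psi_x=\vp$. The property passes to smaller neighbourhoods by restriction.
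\end{proof}

\subsection{The Green's embedding}\label{sec:green}

Assume from now on the hypotheses of Theorem \ref{thmB}. In case (1), we shrink $N_i$ so that $g_i$ is equiregular on it, which is possible by analyticity. We then replace $(g_i,\mu_i)$ by the pair $(\hat g_i,P_{\hat g_i})$ of Lemma \ref{lem:popp}. This changes neither $\gamma_i$ nor $\Lambda_{i,0}$.

Fix $p\in\Gamma$ that is non-characteristic for both structures. In both cases, Theorem \ref{thmA} and analyticity show that $j$ is a local isomorphism between full neighbourhoods of $p$ in $N_1$ and $N_2$. We use it to identify these neighbourhoods, with coordinates $(x,t)$.

Let $\beta(x)\geq0$ be a small smooth function that is positive exactly on a small ball about $p$. As in \cite{LTU,V}, we attach the same set to both manifolds:
\[
Z=\{-\beta(x)<t<0\},\qquad\tilde M_i=M_i\cup\overline Z,\qquad\Omega_i=\tilde M_i^\circ .
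\]
Each $\tilde M_i$ is a compact connected domain with smooth boundary in $N_i$.

For real $F\in C_c^\infty(\Omega_i)$, let $G_iF$ be the unique minimizer in $W_0(\tilde M_i)$ of
\[
I_i(u)=\int_{\tilde M_i}\big(g_i(du,du)-2Fu\big)\mu_i .
\]
Then $-\Delta_iG_iF=F$, so $G_iF$ is smooth in $\Omega_i$. The operator $G_i$ is symmetric, and $\min I_i=-\int F\,G_iF\,\mu_i$. If $F\geq0$, then $I_i(|u|)\leq I_i(u)$, so $G_iF\geq0$. By Theorem \ref{classical}(iii),
\begin{equation}\label{pos}
G_iF>0\ \text{ in }\Omega_i\qquad\text{whenever }F\geq0,\ F\not\equiv0 .
\end{equation}
The next step is standard for elliptic operators. We give it in variational form, as in \cite[\S2]{OAI}, because this requires no boundary regularity.

\begin{proposition}\label{prop:cap}
For $F\in C_c^\infty(Z)$ we have $G_1F=G_2F$ in $Z$.
\end{proposition}

\begin{proof}
Let $u\in C_c^\infty(\Omega_1)$ and $\delta>0$. Then $f=u|_{\p M_1}$ belongs to $C_c^\infty(\Gamma)$. Since $\Lambda_{1,0}=\Lambda_{2,0}$, there is $w\in C^\infty(M_2)$ with boundary value $f$ and $E_0^2(w,w)\leq E_0^1(u,u)+\delta$. The function equal to $w$ on $M_2$ and to $u$ on $\overline Z$ is Lipschitz and vanishes on $\p\tilde M_2$. Hence $\min I_2\leq I_1(u)+\delta$.

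It follows that $\min I_2\leq\min I_1$, and by symmetry the minima are equal. So $G_1$ and $G_2$ have the same quadratic form on $C_c^\infty(Z)$, and polarization completes the proof.
\end{proof}

Fix an open ball $Z_0$ with $\overline{Z_0}\subset Z$, and define
\[
\sG_i:\Omega_i\to C_c^\infty(Z_0)^*,\qquad\sG_i(x)(F)=(G_iF)(x).
\]
This is the Green's kernel with one variable restricted to $Z_0$. We need only the following weak form of its injectivity, whose proof does not use the singularity of the kernel.

\begin{lemma}\label{lem:inj}
If $\psi$ is a local isomorphism from an open subset of $\Omega_i$ to $\Omega_i$ and $\sG_i\circ\psi=\sG_i$, then $\psi=\id$.
\end{lemma}

\begin{proof}
Suppose that $\psi(x)\neq x$. Choose a closed coordinate ball $B$ about $x$ so small that $\psi$ is injective near $B$, that $B\cap\psi(B)=\emptyset$, and that $B\cup\psi(B)$ does not contain $Z_0$. Let $k\in C_c^\infty(B^\circ)$ satisfy $\int k\mu_i=1$, and put
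\[
w=G_i(k-k\circ\psi^{-1}).
\]
Since $\psi$ preserves $\mu_i$, for $F\in C_c^\infty(Z_0)$ we have
\[
\int wF\,\mu_i=\int k\,\big(G_iF-(G_iF)\circ\psi\big)\mu_i=0 .
\]
So $w=0$ in $Z_0$. The set $\Omega_i\setminus(B\cup\psi(B))$ is connected and $w$ is harmonic there. By Theorem \ref{classical}(iv), $w$ vanishes on it. Then $\mathbf 1_Bw$ is smooth and compactly supported, and $-\Delta_i(\mathbf 1_Bw)=k$. Integrating gives $\int k\mu_i=0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}

Call a local isomorphism $\psi$ from an open subset of $\Omega_1$ to $\Omega_2$ \emph{matching} if $\sG_2\circ\psi=\sG_1$. By Proposition \ref{prop:cap}, the identity of $Z$ is matching.

Let $\psi$ and $\psi'$ be matching. Lemma \ref{lem:inj}, applied locally to $\psi'\circ\psi^{-1}$, shows that they agree where both are defined. Applied to $\psi'^{-1}\circ\psi$, it shows that $\psi(x)=\psi'(x')$ implies $x=x'$. So the union of all matching maps is an injective matching map
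\[
\vp:O\to\Omega_2,\qquad Z\subseteq O\subseteq\Omega_1,\qquad\vp|_Z=\id .
\]

\begin{lemma}\label{lem:closed}
Let $V\subseteq\Omega_1$ be open and connected, and let $\psi:V\to N_2$ be a local isomorphism that agrees with $\vp$ near some point $x\in O\cap V$. Then $\psi(V)\subseteq\Omega_2$ and $\psi$ is matching.
\end{lemma}

\begin{proof}
Let $V_1$ be the component of $\psi^{-1}(\Omega_2)$ containing $x$. Let $V_0\subseteq V_1$ be the open set of points near which $\psi$ is matching. It contains $x$.

We first show that $V_0=V_1$. Let $y\in V_1\cap\overline{V_0}$. Suppose that $y\in Z$ or $\psi(y)\in Z$. Since $\vp$ is injective and $\vp|_Z=\id$, the map $\psi$ is the identity at the points of $V_0$ near $y$. So $y=\psi(y)\in Z$, and $\psi=\id$ near $y$ by analyticity. Hence $y\in V_0$. In the remaining case, there is a ball $B$ about $y$ such that $B$ and $\psi(B)$ both avoid $\overline{Z_0}$. For $F\in C_c^\infty(Z_0)$, the function $(G_2F)\circ\psi-G_1F$ is harmonic in $B$ and vanishes on $B\cap V_0$. It vanishes on $B$ by Theorem \ref{classical}(iv), so again $y\in V_0$. As $V_1$ is connected, $V_0=V_1$.

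It remains to show that $V_1=V$. If not, there is $y\in V\cap\p V_1$, and then $\psi(y)\in\p\Omega_2$. Restrict $\psi$ to a diffeomorphism from a neighbourhood of $y$ onto a neighbourhood $V'$ of $\psi(y)$ for which $V'\cap\Omega_2$ is connected. The preimage of $V'\cap\Omega_2$ is connected and meets $V_1$, so it lies in $V_1$.

Take $F\in C_c^\infty(Z_0)$ with $F\geq0$ and $F\not\equiv0$. On $V'$, the extension of $G_2F$ by zero equals
\[
\mathbf 1_{\Omega_2}\,w,\qquad w=(G_1F)\circ\psi^{-1}.
\]
By \eqref{pos}, $w$ is smooth and positive on all of $V'$. Let $X_k$ be the fields in \eqref{sos} for $g_2$. Since $G_2F\in W_0(\tilde M_2)$, each distribution $X_k(\mathbf 1_{\Omega_2}w)$ is locally in $L^2$. Its singular part is the surface measure on $\p\Omega_2$ multiplied by $w$ and by the normal component of $X_k$. Therefore every $X_k$ is tangent to $\p\Omega_2$ near $\psi(y)$, which contradicts \eqref{nonint}.
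\end{proof}

Let $y\in\Omega_1\cap\overline O$. Apply Proposition \ref{prop:ext} at $y$, with $K=\tilde M_2$ and with $V\subset\Omega_1$ connected. The germ of $\vp$ at a point of $O\cap V$ extends to $V$, and the extension is matching by Lemma \ref{lem:closed}. So $y\in O$. Since $\Omega_1$ is connected, $O=\Omega_1$.

Exchanging the two manifolds shows that $\vp$ is onto. Thus $\vp:\Omega_1\to\Omega_2$ is a real-analytic diffeomorphism with $\vp^*g_2=g_1$ and $\vp^*\mu_2=\mu_1$. It is the identity on $\overline Z\cap\Omega_1$, so it maps $M_1^\circ$ onto $M_2^\circ$. By analyticity it equals $j$ near $p$.

Next let $y\in\p M_1$, characteristic or not. Apply Proposition \ref{prop:ext} at $y$, choosing $V$ so that $V\cap M_1^\circ$ is connected. We obtain a local isomorphism on $V$ that agrees with $\vp$ on $V\cap M_1^\circ$. So $\vp|_{M_1^\circ}$ extends analytically across every boundary point. The same holds for its inverse. Hence it extends to a real-analytic diffeomorphism $\vp:M_1\to M_2$.

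Finally, we check that $\vp$ fixes all of $\Gamma$, which may be disconnected. Let $p'\in\Gamma\setminus\{p\}$ be non-characteristic for both structures. Repeat the construction with $Z$ the union of two small disjoint sets, attached at $p$ and at $p'$. The proofs are unchanged, and they give an analytic diffeomorphism $M_1\to M_2$ that equals $j$ near $p$ and fixes $p'$. By analyticity this map is $\vp$. Such points $p'$ are dense in $\Gamma$, so $\vp|_\Gamma=\id$.

This proves (2). In case (1), we have shown that $\vp$ preserves $(\hat g_i,P_{\hat g_i})$, and hence $\gamma_i$. If the original densities were Popp's volumes, then $\hat g_i=g_i$ and $\vp$ is an isometry. \qed

\section{Non-uniqueness for smooth data}\label{sec:non}

Bahouri \cite{Bah} showed that unique continuation can fail for a sum of squares plus a smooth potential. We need an example with real coefficients, in divergence form and without potential. We construct it by chaining separated solutions, a method that goes back to the elliptic examples of Pli\'s \cite{Pli} and Miller \cite{Mil}. There the coefficients are only H\"older continuous. Here they are smooth, because the decay rate of a separated solution already varies for the unperturbed operator, so exponentially small corrections suffice.

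\subsection{A harmonic function that vanishes on a half-space}

On $\R^3$, with coordinates $(t,x,z)$, let
\[
X_1=\p_t,\qquad X_2=\p_x+t\p_z .
\]
Write $\nabla v=(X_1v,X_2v)$ and $\nabla\cdot R=X_1R_1+X_2R_2$. Both fields preserve Lebesgue measure.

\begin{proposition}\label{prop:ucp}
There are $t_0>0$, a smooth real function $v$, and a smooth positive definite symmetric $2\times2$ matrix $\sigma$ on $\{t<t_0\}$, such that $\nabla\cdot(\sigma\nabla v)=0$. Moreover, $v=0$ for $t\leq0$, and $v$ vanishes on no non-empty open subset of $\{0<t<t_0\}$.
\end{proposition}

\begin{proof}
Throughout, $k$ is a large integer and $c,C$ are positive constants independent of $k$. Put
\[
\tau_k=\frac1k,\qquad d_k=\tau_k-\tau_{k+1},\qquad\lambda_k=k^6,\qquad\phi_k=\lambda_k(z-\tau_kx).
\]
Then $d_k\sim k^{-2}$ and $X_2\phi_k=\lambda_k(t-\tau_k)$.

\medskip\noindent\textbf{Separated solutions.}
The equation $f''=s^2f$ has a positive increasing solution that tends to $0$ at $-\infty$, namely the parabolic cylinder function $f(s)=U(0,-\sqrt2s)$. Its asymptotics \cite[Ch.~12]{DLMF} give $f'/f=|s|+O(1)$ on $\R$. Let $f_k(t)$ be a positive multiple of $f\big(\sqrt{\lambda_k}(t-\tau_k)\big)$, with the constants chosen recursively so that
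\[
f_{k+1}(\tau_{k+1})=f_k(\tau_{k+1}).
\]
Then $\nabla\cdot\nabla(f_k\cos\phi_k)=0$. For $|t|\leq1$ we have
\begin{equation}\label{log}
f_k'/f_k=\lambda_k|t-\tau_k|+O(k^3),\qquad|f_k^{(l)}|\leq C_l\lambda_k^lf_k,
\end{equation}
where the second bound follows from the first and the differential equation.

The intervals $\{|t-\tau_{k+1}|\leq d_k/4\}$ are pairwise disjoint. On the $k$-th one, \eqref{log} gives
\[
\big(\log f_k-\log f_{k+1}\big)'\geq\tfrac14(3\lambda_k-\lambda_{k+1})d_k-Ck^3\geq\tfrac13\lambda_kd_k .
\]
Let $J_k^\pm=\{d_k/8\leq\pm(t-\tau_{k+1})\leq d_k/4\}$. Since $\lambda_kd_k^2\sim k^2$, we obtain
\begin{equation}\label{dom}
f_{k+1}\leq e^{-ck^2}f_k\ \text{ on }J_k^+,\qquad f_k\leq e^{-ck^2}f_{k+1}\ \text{ on }J_k^- .
\end{equation}
Integrating \eqref{log} over $[\tau_{k+1},\tau_k]$ also gives $f_{k+1}(\tau_{k+1})\leq e^{-ck^2}f_k(\tau_k)$. Hence
\begin{equation}\label{amp}
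f_k(\tau_k)\leq Ce^{-ck^2}.
\end{equation}

\medskip\noindent\textbf{The function $v$.}
Choose smooth cut-offs $\chi_k(t)$ that rise from $0$ to $1$ in the interior of $J_k^-$, fall from $1$ to $0$ in the interior of $J_{k-1}^+$, and are locally constant elsewhere. We can arrange that $|\chi_k^{(l)}|\leq C_lk^{2l}$. For a large $k_0$, set
\[
v=\sum_{k\geq k_0}\chi_kf_k\cos\phi_k\qquad\text{on }\{t<t_0\},\quad t_0=\tau_{k_0+1}.
\]
At most two terms are non-zero for each $t$, and none for $t\leq0$. By monotonicity and \eqref{dom}, $f_k\leq f_{k-1}(\tau_{k-1})$ on $\supp\chi_k$ for $k>k_0$. So \eqref{log} and \eqref{amp} show that $v$ is smooth across $t=0$. For fixed $t\in(0,t_0)$, it is a non-trivial combination of cosines with distinct frequencies, and so it vanishes on no open set.

Let $e_k=2\chi_k'f_k'+\chi_k''f_k$, which vanishes near $\tau_k$. Then
\begin{equation}\label{err}
\nabla\cdot\nabla v=\sum_ke_k\cos\phi_k=-\nabla\cdot R,\qquad R=\Big(0,\ -\sum_k\frac{e_k\sin\phi_k}{\lambda_k(t-\tau_k)}\Big).
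\end{equation}
The field $R$ vanishes outside the slabs $\{t\in J_k^\pm\}$ and near their boundaries.

\medskip\noindent\textbf{The matrix $\sigma$.}
Consider one such slab. Let $i$ be the dominant index there, so that $i=k$ on $J_k^+$ and $i=k+1$ on $J_k^-$. On the slab, $\chi_i=1$ and $|t-\tau_i|\geq d_k/8$. By \eqref{log},
\[
|\nabla(f_i\cos\phi_i)|^2=f_i'^{\,2}\cos^2\phi_i+\lambda_i^2(t-\tau_i)^2f_i^2\sin^2\phi_i\geq4f_i^2 .
\]
The other term of $v$, which alone contributes to $R$, is controlled by \eqref{dom}. Writing $w=\nabla v$, we get, for every multi-index $\alpha$,
\begin{equation}\label{bounds}
|w/f_i|\geq1,\qquad|\p^\alpha(w/f_i)|\leq C_\alpha k^{C_\alpha},\qquad|\p^\alpha(R/f_i)|\leq C_\alpha k^{C_\alpha}e^{-ck^2}.
\end{equation}
Define $\sigma=I$ outside the slabs, and on the slabs put
\[
\sigma=I+\frac{R\otimes w+w\otimes R}{|w|^2}-\frac{(R\cdot w)\,w\otimes w}{|w|^4}.
\]
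This expression is unchanged when $R$ and $w$ are both divided by $f_i$. By \eqref{bounds}, each derivative of $\sigma-I$ is bounded on the $k$-th pair of slabs by a power of $k$ times $e^{-ck^2}$. So $\sigma$ is smooth across $t=0$, and it is positive definite if $k_0$ is large. Finally, $\sigma\nabla v=\nabla v+R$, and \eqref{err} gives $\nabla\cdot(\sigma\nabla v)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}}

Use coordinates $(t,x,z,y)$ on $\R^n$, with $y\in\R^{n-3}$. Let $M$ be a closed unit ball on which the maximum of $t$ is a number $\eta\in(0,t_0)$, and let $\Gamma=\p M\cap\{t<0\}$. The complement of $\Gamma$ is a cap of height $\eta$, which is as small as we wish. Consider the conductivity
\[
\gamma=\Big(\sum_{a,b=1}^2\sigma_{ab}X_a\otimes X_b+\sum_{l=1}^{n-3}\p_{y_l}\otimes\p_{y_l}\Big)\otimes dt\,dx\,dz\,dy .
\]
Since $[X_1,X_2]=\p_z$, the underlying structure is equiregular, with $Q=n+1$. For small $|\ve|$, the function $c=1+\ve v$ is positive on $M$, satisfies $\dv(\gamma\,dc)=0$, and equals $1$ on $\{t\leq0\}$. By Lemma \ref{lem:popp}, there is a smooth equiregular structure $g_\ve$ with
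\[
g_\ve\otimes P_{g_\ve}=c^2\gamma .
\]

We now argue as in \cite{DKN}. Let $u\in C^\infty(M)$ have boundary value $f\in C_c^\infty(\Gamma)$. Then
\[
\int_M\gamma\big(d(cu),d(cu)\big)=\int_Mc^2\gamma(du,du)+\int_M\gamma\big(dc,d(cu^2)\big).
\]
Integration by parts turns the last integral into a boundary term. That term vanishes, because $dc=0$ on $\Gamma$ and $u=0$ on $\p M\setminus\Gamma$. Moreover, $u\mapsto cu$ is a bijection of the set of smooth extensions of $f$. Taking infima in \eqref{DN}, we see that $\Lambda_{g_\ve,P_{g_\ve},0,\Gamma}$ does not depend on $\ve$.

On the other hand, \eqref{popp} gives
\[
\int_MP_{g_\ve}=\int_M(1+\ve v)^{2Q/(Q-2)}\,P_{g_0}.
\]
Since $v\not\equiv0$ on $M$, this is a strictly convex function of $\ve$. It is therefore injective on some interval. The total Popp volume is invariant under isometries, so the structures $g_\ve$ with $\ve$ in that interval are pairwise non-isometric. \qed

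\end{document}
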